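\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\bu}{\mathbf u}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{obs}[theorem]{Observation}

\title{Instability of blast waves and nonuniqueness of point explosions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
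We prove that the Sedov--Taylor--von Neumann blast wave of the compressible Euler equations is linearly unstable to nonradial perturbations, in two and three dimensions, when the adiabatic exponent is close to one. This confirms the overstability predicted by Vishniac and Ryu. In two dimensions we show further that the instability is nonlinear and that it destroys uniqueness: a point release of energy in a cold uniform gas generates, besides the circular blast wave, a continuum of noncircular ones. Each has a single smooth shock front and is Lipschitz behind it. The proofs use no numerical computation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}
In this paper we show that the point explosion problem of gas dynamics can have more than one piecewise smooth solution. We first locate an unstable zero of an Evans--Lopatinsky determinant attached to the classical self-similar blast wave. In two space dimensions, we then construct exact solutions which leave the blast wave along the corresponding mode, starting from the instant of the explosion.

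The Euler equations for an ideal gas in $\R^d$, $d\in\{2,3\}$, are
\begin{equation}\label{euler}
\begin{aligned}
\partial_t\rho+\Div(\rho\bu)&=0,\\
\partial_t(\rho\bu)+\Div(\rho\bu\otimes\bu)+\nabla p&=0,\\
\partial_t\mathcal E+\Div\big((\mathcal E+p)\bu\big)&=0,
\qquad \mathcal E=\frac{\rho|\bu|^2}{2}+\frac{p}{\gamma-1},
\end{aligned}
\end{equation}
where $\rho$ is density, $\bu$ velocity, $p$ pressure, and $\gamma>1$ the adiabatic exponent. The \emph{point explosion problem} is to solve \eqref{euler} with the data
\begin{equation}\label{data}
\rho=1,\qquad \rho\bu=0,\qquad \mathcal E=E\,\boldsymbol\delta_{x=0}\qquad\text{at }t=0,
\end{equation}
which describe the release of an energy $E>0$ at one point of a cold gas at rest. For $d=2$ this is also the problem of an explosion along a line in $\R^3$. Behind a shock that advances into the cold gas with unit normal $\mathbf n$ and normal speed $V>0$, the Rankine--Hugoniot conditions give
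\begin{equation}\label{RH}
\rho=\frac{\gamma+1}{\gamma-1},\qquad \bu=\frac{2V}{\gamma+1}\,\mathbf n,\qquad p=\frac{2V^2}{\gamma+1}.
\end{equation}
Such a shock is compressive and increases entropy. We work in the following narrow class of solutions.

\begin{definition}\label{blastdef}
A \emph{blast wave of energy $E$} on $(0,T]$ is a weak solution of \eqref{euler} with these properties.
\begin{itemize}
\item[(i)] It equals $(\rho,\bu,p)=(1,0,0)$ for $|x|>\mathcal R(t,x/|x|)$, where $\mathcal R$ is smooth and positive and tends to $0$ uniformly as $t\to0$.
\item[(ii)] On $\{|x|\le\mathcal R\}$ it is locally Lipschitz, and for $x\ne0$ it is smooth with $\rho,p>0$. On the front, \eqref{RH} holds with $V>0$.
\item[(iii)] As $t\to0$, $\rho-1$ and $\rho\bu$ tend to $0$ in $L^1$, and $\mathcal E$ tends weakly to $E\boldsymbol\delta_{x=0}$.
\end{itemize}
\end{definition}

Sedov \cite{Se}, Taylor \cite{Ta} and von Neumann \cite{vN} found a radial, self-similar blast wave $(\bar\rho,\bar\bu,\bar p)$ with front radius
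\[
R(t)=c_{d,\gamma}\,(Et^2)^{1/(d+2)}.
\]
We call it the \emph{Sedov wave} and recall its construction in Section \ref{s:profiles}. Its density vanishes at the origin like $|x|^{d/(\gamma-1)}$, while its pressure stays positive there. For $\gamma$ near $1$, almost all of its mass lies in a thin layer behind the shock.

Using a thin-shell model, Vishniac \cite{Vi} predicted that such a decelerating layer is subject to growing oscillations, or \emph{overstability}. Ryu and Vishniac \cite{RV} solved the linearized Euler equations numerically and found that the spherical Sedov wave is unstable for $\gamma$ below about $1.2$. The phenomenon has since been studied by formal and numerical methods \cite{VR,MN,KWS,SBMM} and in laser experiments \cite{G}. To our knowledge there has been no proof, and the uniqueness of blast waves has likewise been open.

\subsection{Main results}\label{s:main}
By a \emph{normal mode} of degree $\ell$ and exponent $\lambda$ we mean a solution of \eqref{euler}, \eqref{RH}, linearized about the Sedov wave, which separates in similarity variables and whose relative front displacement is $R(t)^\lambda Y_\ell$, with $Y_\ell$ a spherical harmonic of degree $\ell$. We call it \emph{regular} if the perturbations of $\rho$, $p$, $\bu$, divided by $\bar\rho$, $\bar p$, $|\bar\bu|$ respectively, are bounded up to the origin.

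\begin{theorem}[Linear instability]\label{linthm}
Let $d\in\{2,3\}$. For every sufficiently small $\kappa_0>0$ there is $\gamma_0>1$ with the following property. If $1<\gamma<\gamma_0$ and $\ell$ is a positive integer such that
\[
\kappa:=\frac{\gamma-1}{d}\sqrt{\ell(\ell+d-2)}\in[\kappa_0,2\kappa_0],
\]
then the Sedov wave has a regular normal mode of degree $\ell$ whose exponent satisfies
\begin{equation}\label{disp}
\Re\lambda>0,\qquad
\left|\frac{2\lambda^2}{d\sqrt{\ell(\ell+d-2)}}-i\right|\le\kappa^{3/2}.
\end{equation}
\end{theorem}

Such $\ell$ exist for all $\gamma$ close to $1$, and their growth rates are of order $(\gamma-1)^{-1/2}$. In the next statement, $(\bar\rho,\bar\bu,\bar p)$ denotes the interior part of the Sedov wave, continued analytically a little beyond its front.

\begin{theorem}[Nonuniqueness]\label{main}
Let $d=2$. There is $\gamma_0>1$ such that for each $\gamma\in(1,\gamma_0)$ there exist an integer $m\ge2$, an exponent $\lambda$ with $\Re\lambda>0$, and constants $\alpha_0,C>0$ for which the following holds. For all $E,T>0$ and all $\alpha\in\CC$ with $|\alpha|\le\alpha_0$, there is a blast wave of energy $E$ on $(0,T]$, invariant under rotation by $2\pi/m$, whose front satisfies
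\begin{equation}\label{front}
\left|\frac{\mathcal R(t,\theta)}{R(t)}-1-\Re\Big(\alpha\,(t/T)^{\lambda/2}e^{im\theta}\Big)\right|
\le C|\alpha|^2(t/T)^{\Re\lambda}.
\end{equation}
Behind the front,
\begin{equation}\label{close}
\Big|\log\frac{\rho}{\bar\rho}\Big|+\Big|\log\frac{p}{\bar p}\Big|+\frac{|\bu-\bar\bu|}{|\bar\bu|}
\le C|\alpha|(t/T)^{\Re\lambda/2}.
\end{equation}
Different values of $\alpha$ give different solutions of \eqref{euler}--\eqref{data}, and those with $\alpha\ne0$ are not radial.
\end{theorem}

\begin{remark}[Nonlinear instability]
Fix a small $\alpha\ne0$ and start the solution at a time $t_0\ll T$. In similarity variables it is then as close as we please to the Sedov wave; the proof gives this in $C^1$. At time $T$ its front has relative oscillation at least $|\alpha|$. The Sedov wave is therefore nonlinearly unstable. Since the perturbation has $m$-fold symmetry, no change of center, energy or explosion time removes the growth.
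\end{remark}

\subsection{Discussion and open problems}\label{s:discussion}
Convex integration produces nonunique entropy solutions of the multidimensional Euler equations, for instance from Riemann data \cite{CDK,AKKMM}. Those solutions have no regularity on the sets where they oscillate. Numerical evidence for nonuniqueness among more regular flows was given by Elling \cite{El}. The solutions of Theorem \ref{main} have one shock and no other discontinuity, and by \eqref{close} they agree with the Sedov wave to leading order as $t\to0$. On the other hand, our data are measures rather than bounded functions. Rigorous stability results for other self-similar shocks include \cite{HHL}, for the spherical piston, and \cite{Ci}, for Guderley's converging shock, both in radial symmetry. See \cite{CRS} for instability of self-similar implosions.

The principle that instability of a forward self-similar solution should yield nonuniqueness was put forward by Jia and \v Sver\'ak \cite{JS}. It was carried out for forced incompressible flow by Vishik \cite{Vk} and by Albritton, Bru\'e and Colombo \cite{ABC}. Here there is no forcing, and the unstable solution is a given classical one.

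Our method adapts the treatment of hydraulic shock profiles by Yang and Zumbrun \cite{YZ}. In similarity variables the Sedov wave, like their profiles, is a steady solution of a hyperbolic balance law made of a smooth tail and a shock. As they do, we fix the front and use the good unknown to separate the interior problem from the boundary problem. Solvability then reduces to an Evans--Lopatinsky determinant, and the resolvent is controlled at high frequency by a Riccati equation. These tools go back to Erpenbeck \cite{Er}, Majda \cite{Ma} and Alinhac \cite{Al}.

Two further ingredients are needed. The first is a rigorous thin-layer limit $\gamma\to1$, uniform up to the vacuum at the origin and uniform over an unbounded set of frequencies. Formal thin-layer expansions are classical \cite{Ch}, and our limit problem is a relative of the isothermal layer of \cite{VR}. A cancellation at second order in the limiting determinant (Lemma \ref{explem}) places the unstable zero in a region where the modes are regular at the origin.

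The second concerns loss of derivatives, which in \cite{YZ} is overcome by a damping estimate. We instead expand the solution in powers of the unstable mode, as in Lyapunov's first method and the parameterization method \cite{CFL}. All frequencies that occur at order $n$ have real part comparable to $n$, so the resolvent recovers a full derivative. We need no local existence theory for the initial value problem.

Several questions remain open. We give no value for $\gamma_0$, prove nothing about stability for larger $\gamma$, and do not follow the solutions after the perturbation ceases to be small. We also do not obtain Theorem \ref{main} for point explosions in $\R^3$. In the plane, $m$-fold symmetry removes all degrees $0<\ell<m$. On the sphere, products of high harmonics generate low ones, which our resolvent estimates do not cover. A formal computation suggests that their velocity is unbounded at the origin; compare \cite{KWS}.

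\section{Blast wave profiles}\label{s:profiles}
Throughout, we write
\[
\eps=\gamma-1,\qquad \delta=\sqrt{\eps/2},\qquad g=d/2,\qquad k=d/\eps=g/\delta^2,
\]
and take $\eps$ small. Let $R(t)$ be a positive multiple of $t^{2/(d+2)}$, so that $\dot R$ is a multiple of $R^{-g}$. Set
\[
\tau=\log\frac{R(t)}{R(T)},\qquad s=\log\frac{|x|}{R(t)},\qquad \theta=\frac{x}{|x|},\qquad
\bu=\dot Re^s(U\theta+W),\qquad p=\dot R^2P,
\]
with $W$ tangent to the unit sphere. Put $S=P\rho^{-\gamma}$ and $H=e^{2s}\rho/P=e^{2s}(P^\eps S)^{-1/\gamma}$. From now on $\nabla$ and $\Div$ act on the sphere. With $D=\partial_\tau+(U-1)\partial_s+\nabla_W$, smooth solutions of \eqref{euler} correspond to solutions of
\begin{equation}\label{ss}
\begin{aligned}
DU+(U-1-g)U-|W|^2+H^{-1}\partial_s\log P&=0,\\
DW+(2U-1-g)W+H^{-1}\nabla\log P&=0,\\
D\log P+\gamma(\partial_sU+dU+\Div W)&=d,\\
D\log S&=d.
\end{aligned}
\end{equation}
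On a front $s=\Psi(\tau,\theta)$, conditions \eqref{RH} become
\begin{equation}\label{ssRH}
U=\frac{2}{\gamma+1}\,\frac{1+\Psi_\tau}{1+|\nabla\Psi|^2},\quad W=-U\nabla\Psi,\quad
P=e^{2\Psi}(1+\Psi_\tau)U,\quad S=\Big(\frac{\gamma-1}{\gamma+1}\Big)^{\gamma}P.
\end{equation}

We parametrize the classical solution \cite{Se} by the ratio $\chi$ of its kinetic to its internal energy density. Let
\[
N=1+\chi,\quad v=\frac{N}{N+\eps},\quad y=1-v,\quad h=\frac{\chi}{\delta^2v^2},\quad
a=\frac{(N+\eps)\big((1-\eps)N+(1+2/d)\eps\big)}{\gamma N^2-2\eps\chi}.
\]

\begin{proposition}\label{profprop}
Define $\chi(s)$ and $\bar P(s)$ by
\begin{equation}\label{prof}
\chi_s=ka\chi N,\quad \chi(0)=1,\qquad (\log\bar P)_s=\frac{\gamma v_s}{y}+d\chi,\quad \bar P(0)=\frac2{\gamma+1}.
\end{equation}
Then $(U,W,P,H,\Psi)=(v,0,\bar P,h,0)$ is a steady solution of \eqref{ss}--\eqref{ssRH} on $s\le0$.
\end{proposition}

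\begin{proof}
The third equation of \eqref{ss} holds because $\gamma v-1=y\chi$. The first says that
\begin{equation}\label{Gamma}
(\log\bar P)_s=g\Gamma h,\qquad \Gamma:=g^{-1}\big(yv_s+(y+g)v\big).
\end{equation}
This is equivalent to $(\gamma-2\eps\chi/N^2)v_s=\chi\big((d+2y)/N-dy\big)$, which holds because $v_s=da\chi N/(N+\eps)^2$. The last equation says that $(\log\bar S)_s=-d/y$. By the definition of $H$, it is equivalent to
\[
(\log h)_s+(N+\eps)v_s-2=\frac{d}{\gamma}\Big(\frac1y-\eps\chi\Big),
\]
and both sides equal $k((1-\eps)N+\eps)$. At $\chi=1$ we have $v=2/(\gamma+1)$ and $h\bar P=(\gamma+1)/(\gamma-1)$, which gives \eqref{ssRH}.
\end{proof}

This is the Sedov wave; its energy fixes the constant in $R(t)$. Since $ka=k+2+O(\chi)$, as $s\to-\infty$ we have $\chi\asymp e^{(k+2)s}$, $\bar P\asymp1$ and $\bar\rho\asymp e^{ks}$. The profile continues analytically, as a solution of \eqref{ss}, to small $s>0$.

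\begin{obs}[Layer coordinate]\label{layerobs}
We replace $s$ by $z=\log(2\chi/N)$ and write $'=\partial_z$. Then
\[
\chi=\frac{e^z}{2-e^z},\qquad \chi'=\chi N,\qquad \partial_s=ka\,\partial_z .
\]
The function $\chi(z)$ does not depend on $\gamma$. For $z\le0$ we have $e^z/2\le\chi\le e^z$, and the functions $a$, $v$, $\Gamma$ are rational in $\chi$ and equal to $1+O(\delta^2)$ in $C^1$.
\end{obs}

\section{Front-fixing coordinates and perturbation equations}\label{s:pert}
Define the perturbation $Z=(u,w,\phi,\sigma)$ by
\begin{equation}\label{Zdef}
U=v+\delta u,\qquad W=\delta w,\qquad P=\bar Pe^{\phi},\qquad S=\bar Se^{\sigma},
\end{equation}
with solution and profile evaluated at the same physical point. Let the front be $z=\eta(\tau,\theta)$. We fix it by composing $Z$ with the map
\begin{equation}\label{fix}
z\mapsto z+\chi(z)\eta(\tau,\theta),\qquad z\le0.
\end{equation}
With $J=1+\chi'\eta$, this replaces $\partial_\tau$, $\nabla$, $\partial_z$ by
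\begin{equation}\label{chain}
\partial_\tau-J^{-1}\chi\eta_\tau\partial_z,\qquad \nabla-J^{-1}\chi(\nabla\eta)\partial_z,\qquad J^{-1}\partial_z .
\end{equation}
We have subtracted the profile before changing coordinates, so $Z=0$ solves the interior equations for every small $\eta$. Hence $\eta$ is absent from their linearization. This is the defining property of the good unknown of \cite{Al,YZ}.

Divide the first two equations of \eqref{ss} by $g$ and the last two by $g/\delta$. Solve \eqref{ssRH} for $Z|_{z=0}$. Keeping the linear terms on the left, we write the resulting interior and boundary equations as
\begin{equation}\label{nonlin}
\mathcal L(Z,\eta)=\mathcal N(Z,\eta)=(\mathcal N_1,\mathcal N_2,\mathcal N_3,\mathcal N_4,\mathcal N_\partial).
\end{equation}
When $d=2$ we regard $\theta$ as an angle and $w$ as a scalar.

\begin{lemma}\label{structlem}
Let $d=2$, fix $\gamma$, and set
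\[
\mathbf q=\big(u,w,\phi,\sigma,\ u',w',\sigma',\ u_\theta,w_\theta,\sigma_\theta,\ \phi'/\chi,\ \phi_\theta/\chi,\ \eta,\eta_\tau,\eta_\theta\big).
\]
Each of $\mathcal N_1$, $\mathcal N_2$, $\mathcal N_3/\chi$, $\mathcal N_4$ is a bounded continuous function of $(z,\mathbf q)$, for $z\le0$ and $\mathbf q$ in a fixed complex ball about $0$. It is holomorphic in $\mathbf q$ and vanishes to second order at $\mathbf q=0$. The term $\mathcal N_\partial$ is a holomorphic function of $(\eta,\eta_\tau,\eta_\theta)$ vanishing to second order at $0$.
\end{lemma}

\begin{proof}
For small complex $\eta$, the ratio $\chi(z+\chi(z)\eta)/\chi(z)$ is holomorphic in $\eta$ and uniformly close to $1$. The only unbounded coefficient in the equations for $Z$ is $H^{-1}=\delta^2v^2\chi^{-1}e^{(\sigma+\eps\phi)/\gamma}$. It multiplies either a spatial derivative of $\phi$, or $(\log\bar P)_s$, which contains a factor $\chi$ by \eqref{Gamma}. The derivative $Z_\tau$ enters only linearly. This proves the claim for $\mathcal N_1$, $\mathcal N_2$, $\mathcal N_4$.

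Before the change of coordinates, the third equation reads
\[
\phi_\tau+(\delta u-y)\phi_s+\delta w\phi_\theta+\delta(\log\bar P)_su+\gamma\delta(u_s+2u+w_\theta)=0 .
\]
Its quadratic terms contain $\phi'$ or $\phi_\theta$. Every further term created by \eqref{fix} contains a factor $\chi$, by \eqref{chain} and because the coefficients are evaluated at a point displaced by $\chi\eta$. This proves the claim for $\mathcal N_3/\chi$. The claim for $\mathcal N_\partial$ is immediate from \eqref{ssRH}.
\end{proof}

\section{The Evans--Lopatinsky determinant}\label{s:lop}
Let $d\in\{2,3\}$ and $L=\ell(\ell+d-2)$. Take $u,\phi,\sigma,\eta$ proportional to $e^{\lambda\tau}Y_\ell$ and $w$ proportional to $e^{\lambda\tau}\nabla Y_\ell/\sqrt L$, and use the same letters for the amplitudes. If $d=2$ and $\ell=0$, take $w$ proportional to $e^{\lambda\tau}$. Scale the frequencies by
\[
\lambda=g\nu/\delta,\qquad \sqrt L=k\kappa,
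\]
and let $b=2a/(N+\eps)$. Then $\partial_\tau-y\partial_s$ becomes $(g/\delta)(\nu-\delta b\partial_z)$. The interior part of $\mathcal L(Z,\eta)=(f,G)$ is
\begin{subequations}\label{lin}
\begin{align}
\nu u-\delta bu'+\delta c_1u+av^2\phi'/\chi+\Gamma(\sigma+\eps\phi)/\gamma&=f_1,\label{L1}\\
\nu w-\delta bw'+\delta c_2w+\kappa v^2\phi/\chi&=f_2,\label{L2}\\
\nu\phi-\delta b\phi'+\Gamma\chi u/v^2+\gamma(au'+\eps u-\kappa w)&=f_3,\label{L3}\\
\nu\sigma-\delta b\sigma'-(N+\eps)u&=f_4,\label{L4}
\end{align}
\end{subequations}
where $c_2=(2v-1-g)/g$ and $c_1=c_2+v_s/g$ are bounded uniformly in $z$ and $\delta$.

At $z=0$, linearizing \eqref{ssRH} gives
\[
\delta u=(v\lambda-v_s)\Psi,\quad \delta w=-v\sqrt L\,\Psi,\quad
\phi=(2+2\lambda-g\Gamma h)\Psi,\quad \sigma=(2+2\lambda+d/y)\Psi,
\]
with $\Psi=\eta/(ka)$. The boundary part of $\mathcal L(Z,\eta)=(f,G)$ is therefore
\begin{equation}\label{bc}
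Z(0)-\eta\,\Theta=G,
\end{equation}
where $\Theta=(\Theta_u,\Theta_w,\Theta_\phi,\Theta_\sigma)$ is affine in $\nu$. For $|\nu|$ bounded below,
\begin{equation}\label{Theta}
\Theta_u=\nu\big(1+O(\delta)\big),\quad \Theta_w=-\frac\kappa\delta\big(1+O(\delta^2)\big),\quad
\Theta_\phi=-1+O(\delta|\nu|),\quad \Theta_\sigma=2+O(\delta|\nu|).
\end{equation}

\subsection{Admissible frequencies}
Fix $\kappa_0>0$, smaller than an absolute constant determined in the proofs below.

\begin{definition}\label{freqdef}
A \emph{generator} is a pair $(\nu_*,\kappa_*)$ with
\[
\kappa_0\le\kappa_*\le2\kappa_0,\qquad |\nu_*^2-i\kappa_*|\le\kappa_*^{5/2},\qquad \Re\nu_*>0 .
\]
Its \emph{harmonics of order $n\ge1$} are the pairs
\[
\nu=n_1\nu_*+n_2\bar\nu_*,\qquad \kappa=|j|\kappa_*,
\]
where $n_1,n_2\ge0$ are integers, $n=n_1+n_2$ and $j=n_1-n_2$. We denote by $\cU$ the set of all harmonics of all generators.
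\end{definition}

Until Section \ref{s:harm}, the constants $c>0$ and those implicit in $\lesssim$ and $\asymp$ may depend on $\kappa_0$, but not on $\delta$, $z$ or $(\nu,\kappa)\in\cU$. We set
\[
A=\kappa^2/\nu^2,\qquad B=\nu^2,\qquad \omega=|\nu|\sqrt\chi+\kappa,\qquad \Omega=(B+N)(\chi+A).
\]
The weight $\omega$ satisfies $0\le\omega'\le\omega$.

\begin{lemma}\label{freqlem}
Let $(\nu,\kappa)\in\cU$ have order $n$. Then either $\kappa\ge\kappa_0$, or $\kappa=0$ and $\nu$ is real. Moreover,
\begin{equation}\label{freq1}
\Re\nu\ge|\nu|/2,\qquad |B|\ge\kappa_0/3,\qquad |A|\le3\kappa_0,\qquad \Re B\ge-\kappa_0|B|,
\end{equation}
and $|A|\le\frac23|B|$ if $n\ge2$. Finally,
\begin{equation}\label{freq2}
1+\omega\lesssim|\nu|\asymp n,\qquad |\Omega|\lesssim\omega^2,\qquad \Re\Omega\ge\chi+c\,\omega^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\nu_*=\nu_1+i\nu_2$. Both $\nu_1^2$ and $\nu_2^2$ lie within $\kappa_*^{5/2}$ of $\kappa_*/2$, and $|\nu_1^2-\nu_2^2|\le\kappa_*^{5/2}$. Since $\nu=n\nu_1+ij\nu_2$ with $|j|\le n$,
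\[
|B|\ge\max(n^2\nu_1^2,\ j^2|\nu_*|^2),\qquad |A|\le\tfrac98\kappa_*,\qquad
\Re B\ge(n^2-j^2)\nu_1^2-\kappa_*^{1/2}\kappa^2 .
\]
As $\kappa^2=|A||B|$, these give every assertion but the last. They also give
\[
\Re A=\kappa^2\Re B/|B|^2\ge-\kappa_*^{1/2}|A|^2\ge-2\kappa_*^{1/2}\kappa^2 .
\]
From $\Omega=B\chi+\kappa^2+N\chi+NA$ we get $\Re\Omega\ge\chi+\chi(n^2-j^2)\nu_1^2+\kappa^2/2$. The last assertion follows because $(n^2-j^2)\nu_1^2+\kappa^2\gtrsim n^2$.
\end{proof}

\subsection{The interior problem}
Radial perturbations change the pressure at the origin, so we allow for a limit at $z=-\infty$. If $\kappa>0$, put $u_\infty=0$. If $\kappa=0$, require that $u_\infty=\lim_{z\to-\infty}u$ exist. In both cases put
\[
\phi_\infty=-\gamma\eps u_\infty/\nu,\qquad \phi^\flat=\phi-\phi_\infty .
\]
Then
\begin{equation}\label{flat}
\kappa\phi=\kappa\phi^\flat,\qquad \nu\phi+\gamma\eps u=\nu\phi^\flat+\gamma\eps(u-u_\infty).
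\end{equation}
For continuous functions on $(-\infty,0]$, define
\begin{align*}
\|(u,\phi^\flat)\|&=\sup_z\Big(|\nu||u|+\frac{|\nu|}{\omega}|u-u_\infty|+\frac{1+\omega}{\chi}|\phi^\flat|\Big),\\
\|f\|&=\sup_z\Big(|f_1|+|f_2|+\frac{|\nu|}{\omega}|f_3|+|f_4|\Big).
\end{align*}

\begin{proposition}\label{intprop}
Let $\delta$ be sufficiently small, depending on $\kappa_0$, and let $(\nu,\kappa)\in\cU$. Given $f$ with $\|f\|<\infty$ and $(w_0,\phi_0,\sigma_0)\in\CC^3$, system \eqref{lin} has exactly one $C^1$ solution with $(w,\phi,\sigma)(0)=(w_0,\phi_0,\sigma_0)$ and $\|(u,\phi^\flat)\|<\infty$. It satisfies
\begin{equation}\label{intest}
\|(u,\phi^\flat)\|+|\nu|\sup_z\big(\delta|w|+|\sigma|\big)\lesssim M:=\|f\|+|\nu|\big(\delta|w_0|+|\phi_0|+|\sigma_0|\big).
\end{equation}
With a constant depending also on $\delta$,
\begin{equation}\label{derest}
\sup_z\Big(|\nu||Z|+|u'|+|w'|+|\sigma'|+\frac{|\phi'|+\kappa|\phi|}{\chi}\Big)\le C_\delta M .
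\end{equation}
\end{proposition}

The proof is given in Section \ref{s:resolvent}. Three of the four conditions \eqref{bc} can thus always be met. The determinant measures the failure of the fourth.

\begin{definition}\label{lopdef}
Let $Z^\Theta$ be the solution with $f=0$ and $(w_0,\phi_0,\sigma_0)=(\Theta_w,\Theta_\phi,\Theta_\sigma)$. The \emph{Evans--Lopatinsky determinant} is
\[
\Delta(\nu,\kappa)=\nu^{-1}\big(\Theta_u-u^\Theta(0)\big).
\]
\end{definition}

If $\Delta(\nu,\kappa)=0$, then $(Z,\eta)=(Z^\Theta,1)$ is, up to a constant factor, a regular normal mode.

For fixed $\kappa>0$, the function $\Delta$ is holomorphic in $\nu$ near each point of $\cU$. Indeed, by Proposition \ref{intprop}, the map $Z\mapsto(f,w_0,\phi_0,\sigma_0)$ is then an isomorphism from $\{u,w,\phi/\chi,\sigma\in C^1_b\}$ onto $(C_b)^4\times\CC^3$, and it is affine in $\nu$.

\section{Resolvent estimates}\label{s:resolvent}

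\subsection{The thin-layer limit}
Setting $\delta=\eps=0$ in \eqref{lin} and eliminating $w$ and $\sigma$ leads to
\begin{equation}\label{lim}
\frac{\phi'}{\chi}+\Big(\nu+\frac N\nu\Big)u=F_1,\qquad
u'+\chi u+\Big(\nu+\frac{\kappa^2}{\nu\chi}\Big)\phi=F_2 .
\end{equation}
The limit is singular, since $w$ and $\sigma$ have boundary layers at the shock. We therefore admit sources that are large on such a layer. Let
\[
\Lambda(z)=\frac1\delta\exp\Big(\frac{|\nu|z}{10\delta}\Big),\qquad
\|F\|_*=\sup_z\frac{|F_1|+|\nu||F_2|/\omega}{1+\Lambda},
\]
and note that $\int_{-\infty}^0\Lambda\,dz=10/|\nu|$.

Set $\beta=N/(B+N)$. By \eqref{freq1}, $|B+N|^2\ge(1-\kappa_0)(|B|^2+N^2)$. Hence
\begin{equation}\label{beta}
|\beta|\le\tfrac{11}{10},\qquad \Re\beta\ge-\tfrac1{10},\qquad \Re(1-\beta)\ge-\tfrac1{10},\qquad |\nu+N/\nu|\asymp|\nu| .
\end{equation}

\begin{lemma}\label{riclem}
There is $c_0>0$ such that, for $(\nu,\kappa)\in\cU$, the equation
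\begin{equation}\label{ric}
r'=(1+\chi\beta)r-r^2+\Omega
\end{equation}
has a solution on $(-\infty,0]$ with
\[
\Re r\ge1+\varrho,\qquad |r|\lesssim1+\omega,\qquad\text{where }\ \varrho=\frac{c_0\omega^2}{1+\omega}.
\]
If $\kappa=0$, this solution is real.
\end{lemma}

\begin{proof}
At a point where $r=1+\varrho+it$ with $t$ real, \eqref{freq2} and \eqref{beta} give
\[
\Re r'\ge-\varrho-\varrho^2+t^2-\tfrac1{10}\chi(1+\varrho)-\tfrac{11}{10}\chi|t|+\chi+c\omega^2
\ge c\omega^2-2\varrho-\varrho^2 .
\]
For small $c_0$ this exceeds $2\varrho$, and $2\varrho\ge\varrho'$. So the solution with $r=1+\varrho$ at a point $z_0<0$ satisfies $\Re r\ge1+\varrho$ for $z\ge z_0$, as long as it exists. Consequently
\[
|r|'\le(2\chi-\varrho)|r|+|\Omega|,\qquad |\Omega|\lesssim\varrho\,(1+\omega).
\]
Since $\int\chi\,dz\le1$ and $\omega$ is increasing, Gronwall's inequality gives $|r|\lesssim1+\omega$ on $[z_0,0]$. Let $z_0\to-\infty$ along a subsequence, using the Arzel\`a--Ascoli theorem. For $\kappa=0$ all coefficients and data are real.
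\end{proof}

\begin{lemma}\label{limlem}
Let $(\nu,\kappa)\in\cU$. Given $F$ with $\|F\|_*<\infty$ and $\phi_0\in\CC$, system \eqref{lim} has exactly one solution with $\phi(0)=\phi_0$ and $\|(u,\phi)\|<\infty$. It satisfies
\[
\|(u,\phi)\|\lesssim|\nu||\phi_0|+\|F\|_* .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is at most $1$. Put
\[
q=-(\nu+N/\nu)u,\qquad F_3=-(\nu+N/\nu)F_2,\qquad \psi=q-r\phi/\chi .
\]
System \eqref{lim} reads $\phi'=\chi(q+F_1)$, $q'=\chi(\beta-1)q+\Omega\phi/\chi+F_3$. By \eqref{ric}, it is equivalent to
\begin{equation}\label{tri}
\psi'=-\big(r+\chi(1-\beta)\big)\psi+F_3-rF_1,\qquad \phi'=r\phi+\chi(\psi+F_1).
\end{equation}
Here $\Re(r+\chi(1-\beta))\gtrsim1+\omega$ and $|F_3-rF_1|\lesssim1+\omega+|\nu|\Lambda$. The first equation therefore has exactly one bounded solution, obtained by integrating from $-\infty$, and $|\psi|\lesssim1$. The second then determines $\phi$ from $\phi_0$. Since $\|(u,\phi)\|<\infty$ forces $\psi$ to be bounded, only the estimate remains to be proved.

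\emph{Case $\kappa>0$.} Here $\omega\ge\kappa_0$, so $\varrho\asymp1+\omega$. The function $e^{-z}\phi$ solves an equation with coefficient $r-1$ and source $O(1+\Lambda)$. Integrating from $z=0$, and using that $\varrho$ is increasing, we get
\[
|e^{-z}\phi(z)|\lesssim|\phi_0|+\varrho(z)^{-1}+|\nu|^{-1}\lesssim(1+\omega(z))^{-1}.
\]
Hence $|\nu u|\asymp|q|=|\psi+r\phi/\chi|\lesssim1$. This bounds all three terms in the norm.

\emph{Case $\kappa=0$.} Here $\Omega/r$ is real and $\Omega/r\asymp\omega^2/(1+\omega)$. We integrate
\[
q'=\big(\chi(\beta-1)+\Omega/r\big)q-(\Omega/r)\psi+F_3,\qquad q(0)=\psi(0)+r(0)\phi_0=O(1),
\]
from $z=0$. The coefficient $\chi(\beta-1)$ has bounded $L^1$ norm. The source is bounded by a constant times
\[
\Omega/r+\omega\mathbf 1_{\{\omega\le1\}}+|\nu|\Lambda,
\]
and the last two terms have bounded $L^1$ norm, since $\omega\asymp|\nu|e^{z/2}$. Thus $|q|\lesssim1$, and $|\phi|/\chi=|q-\psi|/r\lesssim(1+\omega)^{-1}$. The second equation of \eqref{lim} now gives $|u'|\lesssim\sqrt\chi\,(1+\Lambda)$. So $u_\infty$ exists, and $|u-u_\infty|\lesssim\sqrt\chi=\omega/|\nu|$.
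\end{proof}

\begin{definition}\label{limdef}
Let $(u,\phi)$ be the solution of Lemma \ref{limlem} with $F=0$ and $\phi_0=-1$. Set $\xi_0=u(0)/\nu$. The \emph{limiting determinant} is
\[
\Delta_0=1+A-\xi_0 .
\]
\end{definition}

By Lemma \ref{limlem}, $|\nu\xi_0|\lesssim1$.

\subsection{The full system}

\begin{proof}[Proof of Proposition \ref{intprop}]
Write $X=\|(u,\phi^\flat)\|$.

\emph{Transport equations.} Given $(u,\phi^\flat)$, equations \eqref{L2} and \eqref{L4} determine $w$ and $\sigma$ by integration from $z=0$. For small $\delta$, both $\Re(\nu+\delta c_2)/b$ and $\Re\nu/b$ are at least $|\nu|/10$. Hence
\begin{equation}\label{fast}
|\nu||w|\lesssim M\Lambda+M+X,\qquad |\nu||\sigma|\lesssim M+X .
\end{equation}

\emph{Acoustic equations.} Subtract $\nu^{-1}$ times \eqref{L4} from \eqref{L1}, and add $\gamma\kappa/\nu$ times \eqref{L2} to \eqref{L3}. Using \eqref{flat}, we obtain
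\begin{align*}
&av^2\frac{\phi'}\chi+\delta b\Big(\frac{\sigma'}\nu-u'\Big)+\Big(\nu+\frac{N+\eps}{\nu}+\delta c_1\Big)u
+\Big(\frac\Gamma\gamma-1\Big)\sigma+\frac{\eps\Gamma}{\gamma}\phi=f_1-\frac{f_4}\nu,\\
&\gamma au'-\delta b\Big(\phi'+\frac{\gamma\kappa w'}{\nu}\Big)+\frac{\Gamma\chi u}{v^2}
+\Big(\nu+\frac{\gamma v^2\kappa^2}{\nu\chi}\Big)\phi^\flat+\gamma\eps(u-u_\infty)+\frac{\gamma\delta c_2\kappa w}{\nu}
=f_3+\frac{\gamma\kappa f_2}{\nu}.
\end{align*}
To absorb the derivatives, set $\tilde u=u+C_u$ and $\tilde\phi=\phi^\flat+C_\phi$, where
\begin{equation}\label{corr}
C_u=-\frac{\delta b}{a}\Big(\frac{\phi^\flat}{\gamma}+\frac{\kappa w}{\nu}\Big),\qquad
C_\phi=\frac{\delta b\chi}{av^2}\Big(\frac\sigma\nu-u\Big).
\end{equation}
After division by $av^2$ and $\gamma a$, the two equations become \eqref{lim} for $(\tilde u,\tilde\phi)$, with
\[
F_1=\frac{f_1-f_4/\nu}{av^2}+Q_1,\qquad F_2=\frac{f_3+\gamma\kappa f_2/\nu}{\gamma a}+Q_2 .
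\]
The remainders $Q_1,Q_2$ are linear in $(u,u_\infty,w,\phi^\flat,\sigma)$ and contain no derivatives. By Observation \ref{layerobs} and Lemma \ref{freqlem},
\begin{align*}
|Q_1|&\lesssim\delta\big(|\nu||u|+|\nu||\phi^\flat|+|\phi_\infty|+|\sigma|+\kappa|w|\big),\\
|Q_2|&\lesssim\delta\Big(|u-u_\infty|+\frac{\omega^2}{|\nu|}\Big(|u|+\frac{|\phi^\flat|}{\chi}+\frac{|\sigma|}{|\nu|}\Big)+\frac{\kappa|w|}{|\nu|}\Big).
\end{align*}
The boundary condition becomes $\tilde\phi(0)=\phi_0-\phi_\infty+C_\phi(0)$. We now use \eqref{fast} together with $|\nu|\chi\le\omega$, $\kappa\le\omega\lesssim|\nu|$ and $\delta\Lambda\le1$. The result is
\begin{equation}\label{small}
\|Q\|_*+|\nu|\,|C_\phi(0)-\phi_\infty|\lesssim\delta(M+X),\qquad \|(C_u,C_\phi)\|\lesssim M+\delta X .
\end{equation}
The terms of $F$ that contain $f$ have $\|\cdot\|_*$ norm $\lesssim\|f\|$.

\emph{Contraction.} Given $(u,\phi^\flat)$ of finite norm, compute $w$ and $\sigma$, and then $Q$, $C_u$, $C_\phi$. Solve for $(\tilde u,\tilde\phi)$ by Lemma \ref{limlem}, and return $(\tilde u-C_u,\tilde\phi-C_\phi)$. This map is affine. By \eqref{small}, its linear part has norm $\lesssim\delta$ and its value at $0$ has norm $\lesssim M$. For small $\delta$ it has a unique fixed point, and there $X\lesssim M$.

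At the fixed point, $\tilde u,\tilde\phi,w,\sigma$ are $C^1$. So are $u$ and $\phi^\flat$, since the pointwise relation between $(u,\phi^\flat)$ and $(\tilde u,\tilde\phi)$ has determinant $1+O(\delta^2)$. Fixed points are thus exactly the required solutions, and \eqref{fast} completes the proof of \eqref{intest}.

\emph{Derivatives.} The undifferentiated terms in \eqref{derest} are bounded by \eqref{intest}. Equations \eqref{L2} and \eqref{L4} then bound $w'$ and $\sigma'$. Equations \eqref{L1} and \eqref{L3} form a linear system for $(\phi'/\chi,u')$ with matrix $I+O(\delta)$ and right side bounded by $C_\delta M$.
\end{proof}

\begin{corollary}\label{convcor}
For $(\nu,\kappa)\in\cU$ we have $|\Delta-\Delta_0|\lesssim\delta$.
\end{corollary}

\begin{proof}
Apply the preceding proof to $Z^\Theta$. By \eqref{Theta}, $M\lesssim|\nu|^2$. Lemma \ref{limlem} and \eqref{small} give
\[
\tilde u(0)=-\nu\xi_0\Theta_\phi+O(\delta M/|\nu|)=\nu\xi_0+O(\delta|\nu|).
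\]
At $z=0$ we have $b/a=2/(2+\eps)$, so \eqref{corr} and \eqref{Theta} give $C_u(0)=\kappa^2/\nu+O(\delta|\nu|)$. Therefore $u^\Theta(0)=\nu(\xi_0-A+O(\delta))$, while $\Theta_u=\nu(1+O(\delta))$.
\end{proof}

\begin{remark}
The term $A$ in $\Delta_0$ comes from the boundary layer in $w$. A tilted shock injects a large tangential velocity into a thin sublayer, and the resulting mass flux survives in the limit. This lateral flow of mass is the mechanism of \cite{Vi}.
\end{remark}

\section{Linear instability}\label{s:linear}

\subsection{The limiting determinant}
In this subsection the constants in $O(\cdot)$ are absolute. Let $F=0$ in \eqref{lim}, and set $\xi=u/\nu$ and $\vartheta=\xi+\phi/\chi$. Then
\begin{equation}\label{hom}
\xi'=A\xi-(\chi+A)\vartheta,\qquad \vartheta'=(A-B)\xi-(\chi+N+A)\vartheta .
\end{equation}
Since $\partial_z=\chi N\partial_\chi$, this system has a regular singular point at $\chi=0$, with exponents given by $\mu(\mu+1)=A(1+B)$.

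Suppose that $|A(1+B)|<1/8$. One exponent then satisfies $|\mu|<1/4$, and the other is $-1-\mu$. There is a Frobenius solution $(\xi,\vartheta)$ with $\xi\sim\chi^\mu$ such that $\chi^{-\mu}(\xi,\vartheta)$ is analytic in $\chi\in[0,1]$ and in $(A,B)$. The Wronskian of \eqref{hom} is of order $\chi^{-1}$, so every independent solution is unbounded. The solution in Definition \ref{limdef} has $(\xi,\vartheta)$ bounded, and is therefore a multiple of the Frobenius solution. Hence
\begin{equation}\label{frob}
\Delta_0=1+A-\frac{\xi}{\xi-\vartheta}\Big|_{\chi=1}.
\end{equation}
We use \eqref{frob} to define $\Delta_0$ as an analytic function of $(A,B)$ wherever $|A(1+B)|<1/8$ and the denominator is nonzero.

\begin{lemma}\label{explem}
Near $A=B=0$,
\[
\Delta_0=\tfrac12(A+B)\big(1+(A-B)\log2\big)+O(|A|^3+|B|^3).
\]
\end{lemma}

\begin{proof}
Write $O_i$ for $O(|A|^i+|B|^i)$. At $A=B=0$ the Frobenius solution is $(1,0)$. So $K=\vartheta/\xi$ is $O_1$, uniformly for $\chi\in[0,1]$. By \eqref{hom},
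\[
\frac{d}{d\chi}(\chi NK)=A-B-2AK+(\chi+A)K^2 .
\]
Integration from $\chi=0$ gives $K=(A-B)/N+O_2$. We insert this on the right and use
\[
\int_0^1\frac{d\chi}{N}=\log2,\qquad \int_0^1\frac{\chi\,d\chi}{N^2}=\log2-\frac12 .
\]
This yields
\[
2K(1)=A-B-(A-B)(A+B)\log2-\tfrac12(A-B)^2+O_3 .
\]
Finally, $\Delta_0=1+A-(1-K(1))^{-1}=A-K(1)-K(1)^2+O_3$.
\end{proof}

\begin{lemma}\label{nonreslem}
If $\kappa_0$ is sufficiently small, then $|\Delta_0|\gtrsim1$ at all harmonics of order $n\ge2$.
\end{lemma}

\begin{proof}
\emph{Small $B$.} Since $|A|\le\frac23|B|$, Lemma \ref{explem} provides an absolute $B_0>0$ such that $|\Delta_0|\ge|B|/12\ge\kappa_0/36$ whenever $|B|\le B_0$.

\emph{Large $B$.} Let $|\nu|\ge1$, and let $(u,\phi)$ be as in Definition \ref{limdef}. From \eqref{lim},
\[
(N\phi\bar u)'=-N\chi\Big(\nu+\frac N\nu\Big)|u|^2-N\,\overline{\Big(\nu+\frac{\kappa^2}{\nu\chi}\Big)}\,|\phi|^2 .
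\]
Integrate the real part, using $\Re\nu\ge|\nu|/2$ and $\phi(0)=-1$. This gives
\[
I:=|\nu|\int_{-\infty}^0\Big(\chi|u|^2+\Big(1+\frac{|A|}\chi\Big)|\phi|^2\Big)dz\le4|u(0)| .
\]
On the other hand, since $\chi+|A|\le2$,
\[
|u(0)|^2=\int_{-\infty}^0(\chi|u|^2)'\,dz\le\int_{-\infty}^0\Big(\chi|u|^2+2|\nu|(\chi+|A|)|\phi||u|\Big)dz\le3I .
\]
Thus $|\xi_0|\le12/|\nu|$. Hence $|\Delta_0|\ge1/2$ for $|B|\ge B_1:=48^2$.

\emph{Intermediate $B$.} First let $A=0$, $\Re B\ge0$ and $B\ne0$. The Frobenius solution satisfies
\[
(\chi N\vartheta\bar\xi)'=-\chi N\big(B|\xi|^2+\chi|\vartheta|^2\big).
\]
After integration, $\vartheta\bar\xi$ at $\chi=1$ is nonzero and has nonpositive real part. So $K(1)$ is finite and nonzero, with $\Re K(1)\le0$. It follows that $\Delta_0=-K(1)/(1-K(1))$ is defined and nonzero.

By continuity, $|\Delta_0|$ is bounded below on a neighborhood of the compact set
\[
\{A=0,\ \Re B\ge0,\ B_0\le|B|\le B_1\}.
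\]
This neighborhood does not depend on $\kappa_0$. For small $\kappa_0$ it contains, by \eqref{freq1}, all harmonics with $B_0\le|B|\le B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linthm}]
Fix $\kappa\in[\kappa_0,2\kappa_0]$ and let $B=\nu^2$ range over the disc $|B-i\kappa|\le\kappa^{5/2}$, with $\Re\nu>0$. On this disc,
\[
\frac{A+B}{2}=(B-i\kappa)\frac{B+i\kappa}{2B}=(B-i\kappa)\big(1+O(\kappa^{3/2})\big).
\]
Lemma \ref{explem} gives $\Delta_0=B-i\kappa+O(\kappa^3)$. Take $\kappa_0$ small and then $\delta$ small. By Corollary \ref{convcor},
\[
|\Delta-(B-i\kappa)|<\kappa^{5/2}
\]
on the whole disc. By Rouch\'e's theorem $\Delta$ has a zero in the disc, which gives a regular normal mode. Its exponent satisfies $\lambda^2=gkB=g\sqrt L\,B/\kappa$, and this is \eqref{disp}.
\end{proof}

\subsection{Invertibility at the higher harmonics}\label{s:harm}
From here on, $\kappa_0$ and $\gamma$ are fixed, and constants may depend on both.

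\begin{proposition}\label{invprop}
Let $\kappa_0$ and then $\delta$ be sufficiently small, and let $(\nu,\kappa)$ be a harmonic of order $n\ge2$. For $G\in\CC^4$ and $\|f\|<\infty$, problem \eqref{lin}, \eqref{bc} has exactly one solution $(Z,\eta)$ with $\|(u,\phi^\flat)\|<\infty$. With $C$ independent of $n$ and $j$,
\begin{equation}\label{invest}
\begin{aligned}
&\sup_z\Big(n|Z|+|u'|+|w'|+|\sigma'|+\frac{|\phi'|+|j||\phi|}{\chi}\Big)+n^2|\eta|\\
&\hspace{3cm}\le C\Big[\sup_z\Big(|f_1|+|f_2|+\frac{|f_3|}{\chi}+|f_4|\Big)+n|G|\Big].
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
By Corollary \ref{convcor} and Lemma \ref{nonreslem}, $|\Delta|$ is bounded below uniformly in $n\ge2$ and $j$. Let $Z^0$ be the solution of Proposition \ref{intprop} with source $f$ and boundary values $(G_w,G_\phi,G_\sigma)$. Any solution has the form $Z=Z^0+\eta Z^\Theta$. The remaining boundary condition holds exactly when
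\[
\eta=\frac{u^0(0)-G_u}{\nu\,\Delta(\nu,\kappa)} .
\]
Let $M'$ be the bracket in \eqref{invest}. Since $|\nu|/\omega\le1/\chi$ and $|\nu|\asymp n$, the solution $Z^0$ has $M\le CM'$. By \eqref{intest}, $n^2|\eta|\le CM'$. The solution $\eta Z^\Theta$ has $M\le Cn^2|\eta|$. Now apply \eqref{derest} to both.
\end{proof}

\section{Nonlinear instability and nonuniqueness}\label{s:nonlinear}
Let $d=2$. Choose an integer $m\ge2$ with $\kappa_*:=m/k\in[\kappa_0,2\kappa_0]$, which is possible for all small $\eps$. Let $\nu_*$ be the zero of $\Delta(\cdot,\kappa_*)$ found above, so that $(\nu_*,\kappa_*)$ is a generator. Set
\[
\lambda=\nu_*/\delta,\qquad \zeta=e^{\lambda\tau+im\theta}.
\]
We look for a solution of \eqref{nonlin} for $\tau\le0$, where $|\zeta|\le1$, in the form
\begin{equation}\label{series}
\mathcal V=(Z,\eta)=\sum_{n_1+n_2\ge1}(Z_{n_1n_2}(z),\eta_{n_1n_2})\,\zeta^{n_1}\bar\zeta^{n_2}.
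\end{equation}

Let $\mathbb X$ be the Banach space of such series with $C^1$ coefficients, normed by the sum over $(n_1,n_2)$ of the left side of \eqref{invest}. Let $\mathbb Y$ be the Banach space of series $(f,G)$ with continuous coefficients and only terms of order $n\ge2$, normed by the sum of the brackets in \eqref{invest}.

On the monomial $\zeta^{n_1}\bar\zeta^{n_2}$, the operator $\mathcal L$ acts as \eqref{lin}, \eqref{bc} at the corresponding harmonic of $(\nu_*,\kappa_*)$. For $j\ne0$ the tangential amplitudes differ from those of Section \ref{s:lop} by a factor $i\sgn j$, which does not affect the norms. Proposition \ref{invprop} therefore defines a bounded right inverse
\[
\mathcal L^{-1}:\mathbb Y\to\mathbb X ,
\]
whose values contain only terms of order $n\ge2$.

\begin{lemma}\label{quadlem}
The map $\mathcal N$ sends a ball about $0$ in $\mathbb X$ into $\mathbb Y$, with $\mathcal N(0)=0$ and
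\[
\|\mathcal N(\mathcal V)-\mathcal N(\tilde{\mathcal V})\|_{\mathbb Y}
\le C\big(\|\mathcal V\|_{\mathbb X}+\|\tilde{\mathcal V}\|_{\mathbb X}\big)\|\mathcal V-\tilde{\mathcal V}\|_{\mathbb X}.
\]
\end{lemma}

\begin{proof}
Power series in $(\zeta,\bar\zeta)$ with coefficients in $C_b((-\infty,0])$ form a Banach algebra, the norm being the sum of the sup norms of the coefficients. The derivatives $\partial_\tau$ and $\partial_\theta$ multiply a coefficient by $n_1\lambda+n_2\bar\lambda=O(n)$ and by $ijm$. So each entry of the vector $\mathbf q$ of Lemma \ref{structlem} lies in this algebra, has no constant term, and has norm at most $C\|\mathcal V\|_{\mathbb X}$.

By that lemma and Cauchy's estimates, $\mathcal N_1$, $\mathcal N_2$, $\mathcal N_3/\chi$, $\mathcal N_4$ are power series in $\mathbf q$ that begin with quadratic terms. Their coefficients lie in $C_b$ and grow at most geometrically with the degree. Substitution gives the required bounds for the interior terms, and shows that only orders $n\ge2$ occur.

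For $\mathcal N_\partial$ we argue in the same way, in the algebra of scalar series with norm $\sum(1+n)|G_{n_1n_2}|$. It contains $\eta$, $\eta_\tau$ and $\eta_\theta$ because of the weight $n^2$ in \eqref{invest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Construction.} Let $\mathcal V_*\zeta$ be the unstable mode, normalized so that its front displacement in the variable $s$ is $\zeta$. By \eqref{derest},
\[
\mathcal V^{(1)}=\Re(\alpha\mathcal V_*\zeta)
\]
belongs to $\mathbb X$, and $\mathcal L\mathcal V^{(1)}=0$. By Lemma \ref{quadlem}, for small $|\alpha|$ the map
\[
\mathcal V\mapsto\mathcal V^{(1)}+\mathcal L^{-1}\mathcal N(\mathcal V)
\]
is a contraction of the ball $\|\mathcal V\|_{\mathbb X}\le2\|\mathcal V^{(1)}\|_{\mathbb X}$. Its fixed point solves \eqref{nonlin}, and $\|\mathcal V-\mathcal V^{(1)}\|_{\mathbb X}\le C|\alpha|^2$.

Equations \eqref{nonlin} are real, and the solution in Proposition \ref{invprop} is unique. The map therefore preserves the symmetry $\mathcal V_{n_2n_1}=\overline{\mathcal V_{n_1n_2}}$, and the fixed point is real.

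For $\tau\le0$, the series \eqref{series} and its first derivatives converge uniformly. Their sum is a classical solution, $2\pi/m$-periodic in $\theta$, with
\begin{equation}\label{ptwise}
|\mathbf q|+|Z_\tau|\le C|\alpha|e^{\tau\Re\lambda},\qquad
|\Psi-\Re(\alpha\zeta)|\le C|\alpha|^2e^{2\tau\Re\lambda}.
\end{equation}
For small $|\alpha|$ the map \eqref{fix} is a diffeomorphism and $1+\Psi_\tau>0$. We thus obtain a solution of \eqref{ss}--\eqref{ssRH}. Since $\tau=\frac12\log(t/T)$ and $\rho/\bar\rho=e^{(\phi-\sigma)/\gamma}$, estimates \eqref{front} and \eqref{close} follow from \eqref{ptwise}.

\emph{Regularity.} For $\tau<0$ we have $|\zeta|<1$, so the series for $\eta$, $Z$ and $Z'$ may be differentiated any number of times in $\tau$ and $\theta$. At $(Z,\eta)=0$ the matrix multiplying $(u',w',\phi'/\chi,\sigma')$ in the interior equations is uniformly invertible, as seen in the proof of \eqref{derest}. It remains so for small $|\alpha|$. The equations then express $Z'$ as a smooth function of $z$, $Z$, $\eta$ and their first derivatives in $\tau$ and $\theta$. By induction $Z$ is smooth for $\tau<0$, $z\le0$. To include $t=T$, we perform the construction with $2T$ in place of $T$ and rescale $\alpha$.

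By \eqref{ptwise}, the functions $U$, $W$, $\phi$, $\sigma$ have bounded first derivatives in $(\tau,s,\theta)$, and $|\phi_s|+|\phi_\theta|\le C\chi$. Recall that $\chi\asymp e^{(k+2)s}$ and $\bar\rho\asymp e^{ks}$, with $k>1$. Hence $\rho$, $\bu$ and $p$ are locally Lipschitz up to $x=0$ for $t>0$. They satisfy \eqref{euler} almost everywhere behind the front and \eqref{RH} on it. Together with the gas at rest, they form a weak solution.

\emph{Initial data.} The functions $\rho-1$, $\rho\bu$ and $\mathcal E$ are supported in a disc of radius $O(t^{1/2})$, on which $\rho=O(1)$ and $|\bu|=O(t^{-1/2})$. So $\rho-1$ and $\rho\bu$ tend to $0$ in $L^1$. The total energy is constant in time. By \eqref{front} and \eqref{close} it tends, as $t\to0$, to the energy $E$ of the Sedov wave. Since $\mathcal E\ge0$, it follows that $\mathcal E\rightharpoonup E\boldsymbol\delta_{x=0}$. The solution is a blast wave of energy $E$.

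Finally, \eqref{front} gives
\[
\alpha=\lim_{t\to0}\ \frac{(t/T)^{-\lambda/2}}{\pi}\int_0^{2\pi}\frac{\mathcal R(t,\theta)}{R(t)}\,e^{-im\theta}\,d\theta .
\]
So the solution determines $\alpha$, and it is not radial if $\alpha\ne0$.
\end{proof}

\end{document}
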